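\documentclass{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem*{mainm}{Main Theorem}

\newcommand{\K}{\mathbf{K}}
\newcommand{\lea}{\le_{\K}}
\newcommand{\LS}{\operatorname{LS}}
\newcommand{\Add}{\operatorname{Add}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\ccr}{\operatorname{card}(R)+\aleph_0}
\newcommand{\N}{\mathcal{N}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\rest}{{\upharpoonright}}

\title{Categoricity in abstract elementary classes of modules}
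\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We describe categoricity algebraically for all abstract elementary classes of modules. Suppose that such a class has arbitrarily large models and is categorical in some $\lambda$ above its L\"owenheim--Skolem number $\kappa$. Then there are a module $B$ and a strongly indecomposable module $U$ such that every model of cardinality $\mu\geq\min(\lambda,\beth_{(2^{2^\kappa})^+})$ is isomorphic to $B\oplus U^{(\mu)}$. Neither amalgamation nor tameness is assumed.

If $\kappa=\aleph_0$, the bound drops to $\beth_{(2^{\aleph_0})^+}$, so Shelah's Categoricity Conjecture holds for these classes. Its original version for $L_{\omega_1,\omega}$ holds for modules as well. If the class is closed under direct sums, the bound drops to $\kappa^+$.
\end{abstract}

\maketitle

\section{Introduction}

A class of modules is \emph{$\lambda$-categorical} if it has exactly one member of cardinality $\lambda$ up to isomorphism. Write $h(\chi)=\beth_{(2^\chi)^+}$. \emph{Shelah's Categoricity Conjecture} predicts that an abstract elementary class (AEC) $\K$ which is categorical in some $\lambda\geq h(\LS(\K))$ is categorical in all such $\lambda$. The original version concerns sentences of $L_{\omega_1,\omega}$ and has threshold $\beth_{\omega_1}$.

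Mazari-Armida \cite{MA} verified the conjecture for the locally pure-injective, flat, absolutely pure and locally injective modules. He also determined the rings over which these classes are categorical in a tail of cardinals, with an explicit structure theorem for the last two classes when the ring is commutative. Trlifaj \cite{Trl} proved the conjecture for AECs of roots of Ext. Transfer theorems were then obtained by \v{S}aroch and Trlifaj \cite{ST} for deconstructible classes and by Zhang \cite{Zha} for the classes $\Add(M)$. The last two families need not be AECs, and all of these classes are closed under direct sums.

For arbitrary AECs, a recent preprint of OpenAI \cite{OA1} proves that some threshold depending only on $\LS(\K)$ works, but gives no value for it. (Earlier announcements by Esp\'{\i}ndola are discussed there.) The companion preprint \cite{OA2} shows that under CH the threshold $h(\LS(\K))$ fails for an AEC with $\LS(\K)=\aleph_0$.

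We treat every AEC of modules, whatever its strong submodule relation. The \emph{$T$-local} modules in the statement are the strongly indecomposable modules whose non-invertible endomorphisms are locally $T$-nilpotent (Definition \ref{tlocal}).

\begin{mainm}
Assume $\K$ is an AEC of left $R$-modules with arbitrarily large models, $\kappa=\LS(\K)$, and $\K$ is $\lambda$-categorical in \emph{some} $\lambda>\kappa$. There are a module $B$ and a $T$-local module $U$, both of cardinality at most $\kappa$, such that $B\oplus U^{(\mu)}$ is the unique model of cardinality $\mu$ in each of the following cases.
\begin{enumerate}
\item (Theorem \ref{up}) $\mu\geq\lambda$.
\item (Theorem \ref{powers}) $\mu>\kappa$ and $\K$ is closed under direct sums of copies of a module. In this case $B$ can be omitted.
\item (Theorem \ref{countable}) $\mu\geq h(\kappa)$ and $U$ is countably generated, which is automatic if $\kappa=\aleph_0$.
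\item (Theorem \ref{general}) $\mu\geq h(2^\kappa)$.
\end{enumerate}
\end{mainm}

Arbitrarily large models exist automatically when $\lambda\geq h(\kappa)$. Hence (3) proves Shelah's Categoricity Conjecture for all AECs of modules with countable L\"owenheim--Skolem number, which is the case in which \cite{OA2} refutes it for general AECs. We also prove the $L_{\omega_1,\omega}$ version for modules (Theorem \ref{infinitary}). Part (4) gives an explicit threshold with no further hypothesis. We do not obtain the conjectured threshold in full: when $U$ is not countably generated, downward transfer into the interval $[h(\kappa),h(2^\kappa))$ remains open.

Part (1) fails for general AECs \cite{HS}. It does not follow from the transfer theorems for tame classes with amalgamation, such as \cite{GV}, because AECs of modules need be neither stable \cite{PS} nor tame \cite{HMW}.

Part (2) extends the main theorem of \cite{MA} from four classes to all AECs closed under direct sums. It also removes the commutativity assumption: the absolutely pure modules are categorical in a tail exactly when $R\cong M_n(k)$ for a local left artinian ring $k$ (Corollary \ref{rings} and Remark \ref{four}). The proof of (2) uses only module theory and the AEC axioms, which answers \cite[Question 4.3]{MA}.

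The key to the general case is that an Ehrenfeucht--Mostowski module over a dense order is always a direct sum of small modules (Theorem \ref{decomp}). Such a module has so many automorphisms that the AEC axioms force most split embeddings to be strong.

The paper has four sections. Section 2 collects the algebraic tools and the facts on AECs that we need. Section 3 proves the Main Theorem and gives applications and examples. Section 4 states what is left open.

\section{Basic results and preliminaries}

\subsection{Basic results}
Throughout, $R$ is a non-zero associative ring with unity, modules are left $R$-modules, and $\|M\|$ is the cardinality of $M$. We fix a cardinal $\kappa\geq\ccr$ and call a module \emph{small} if $\|M\|\leq\kappa$. Summand always means direct summand. $\Add(V)$ is the class of summands of the modules $V^{(Z)}$.

\begin{fact}[Kaplansky--Walker, {\cite[26.1]{AF}}]\label{walker}
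A summand of a direct sum of small modules is a direct sum of small modules.
\end{fact}

If $V$ and $X\in\Add(V)$ are small, then $X$ is a summand of $V^{(\kappa)}$, so $X\oplus V^{(\kappa)}\cong V^{(\kappa)}$ by Eilenberg's swindle. We use this without comment.

\begin{lemma}\label{support}
If $A\oplus X^{(\lambda)}=B\oplus P$ with $B$ small and $\lambda>\kappa$, then $X$ is isomorphic to a summand of $P$.
\end{lemma}
\begin{proof}
We have $B\subseteq A\oplus X^{(Y)}$ for some $Y\subseteq\lambda$ with $|Y|\leq\kappa$. Any other copy of $X$ is a summand of the quotient by $B$.
\end{proof}

\begin{defin}\label{tlocal}
A non-zero module $U$ is \emph{strongly indecomposable} if $\End(U)$ is local. It is \emph{$T$-local} if, in addition, for every $x\in U$ and all non-invertible $f_1,f_2,\ldots\in\End(U)$ there is $n$ with $f_n\cdots f_1(x)=0$.
\end{defin}

These are the indecomposable modules with a perfect decomposition in the sense of \cite{AS}. For the rest of this subsection $U$ is $T$-local and $\m$ is the maximal ideal of $\End(U)$. By $T$-nilpotence some non-zero $u\in U$ is killed by $\m$. Thus $f(u)=0$ if and only if $f\in\m$. For $X\in\Add(U)$ let
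\[S(X)=\{g(u): g\in\Hom(U,X)\}.\]
This is a right vector space over $\End(U)/\m$ via $g(u)\cdot e=g(e(u))$, and homomorphisms induce linear maps. If $\iota_z$ are the coordinate embeddings, then the elements $\iota_z(u)$ form a basis of $S(U^{(Z)})$. The next lemma belongs to the theory of locally $T$-nilpotent families \cite{Har,AS}. We include the short proof.

\begin{lemma}\label{mono}
Let $X\in\Add(U)$. Every basis of $S(X)$ is the standard basis of some decomposition $X=U^{(Y)}$. Every monomorphism between modules in $\Add(U)$ splits.
\end{lemma}
\begin{proof}
Suppose first that $f:U^{(Y)}\to U^{(Z)}$ is bijective on $S$. Choose $g:U^{(Z)}\to U^{(Y)}$ inducing the inverse. All matrix entries of $j=1-gf$ lie in $\m$. For $x$ in one copy of $U$, the composable sequences of entries of $j$ that do not kill $x$ form a finitely branching tree with no infinite branch. By K\"onig's lemma $j$ is locally nilpotent, so $gf$ is invertible. The same holds for $fg$, so $f$ is an isomorphism.

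If $X\oplus X'=U^{(Z)}$, bases of $S(X)$ and $S(X')$ give maps $U^{(Y)}\to X$ and $U^{(Y')}\to X'$. Their sum is bijective on $S$, hence an isomorphism. This proves the first assertion. A monomorphism $X\to X''$ in $\Add(U)$ is injective on $S$. Extending the image of a basis to a basis of $S(X'')$, we extend the monomorphism to an isomorphism $X\oplus U^{(Y)}\to X''$.
\end{proof}

Write $X\sqsubseteq Y$ if $X$ is a summand of $Y$ and $Y/X\in\Add(U)$. This relation is transitive, and every member of a continuous $\sqsubseteq$-chain is $\sqsubseteq$ the union. For $X\subseteq Y\subseteq Z$ we have:
\begin{align}
X\sqsubseteq Y\text{ and }X\sqsubseteq Z&\ \Longrightarrow\ Y\sqsubseteq Z,\label{eq1}\\
X\sqsubseteq Z\text{ and }Y\sqsubseteq Z&\ \Longrightarrow\ X\sqsubseteq Y.\label{eq2}
\end{align}
For \eqref{eq1}, apply Lemma \ref{mono} to $Y/X\subseteq Z/X$. For \eqref{eq2}, note that $Y/X$ is a summand of $Z/X$.

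\begin{lemma}\label{cancel}
Assume $U$ and $B$ are small and $B\cong B\oplus U^{(\kappa)}$. If $\|N\|>\kappa$ and $N\oplus U^{(\nu)}\cong B\oplus U^{(\nu)}$ for some $\nu$, then $N\cong B\oplus U^{(\|N\|)}$.
\end{lemma}
\begin{proof}
Write $M=N\oplus P=B\oplus P'$ with $P\cong P'\cong U^{(\nu)}$. By Fact \ref{walker}, $N=N_0\oplus N_1$ with $N_0$ small and $B\subseteq N_0\oplus P$. Then $N_1$ is a summand of $M/B$, so $N_1\cong U^{(\|N\|)}$ and $N_0\sqsubseteq M$. Choose $G\sqsubseteq M$ with $N_0\subseteq G\cong B$. By \eqref{eq2}, $N_0\oplus U^{(\kappa)}\cong G\oplus U^{(\kappa)}\cong B$, and the result follows.
\end{proof}

The last lemma of this subsection is used only in Theorem \ref{general}.

\begin{lemma}\label{forth}
Let $D$ be a submodule of $P\in\Add(U)$. Assume that for every finite tuple $\bar x$ from $D$ and every $y\in P$, some $\sigma\in\End(P)$ fixes $\bar x$ and has $\sigma(y)\in D$. Then $D\in\Add(U)$.
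\end{lemma}
\begin{proof}
The group $W=D\cap S(P)$ is a subspace of $S(P)$, because an endomorphism fixing $w$ fixes $w\cdot e$. By Lemma \ref{mono} we may write $P=U^{(Z)}$ with $W=S(U^{(Z_0)})$ for some $Z_0\subseteq Z$. We show that the projection $\pi:D\to U^{(Z_0)}$ is bijective.

Let $z\in Z_0$ and $y\in U$. Choose $\sigma$ fixing $\iota_z(u)$ with $\sigma\iota_z(y)\in D$. The map $\pi\sigma\iota_z-\iota_z$ kills $u$, so its coordinates lie in $\m$. Hence, if $\iota_z(y)\notin\pi(D)$, then $\iota_{z'}(f(y))\notin\pi(D)$ for some $z'\in Z_0$ and $f\in\m$. Iterating this contradicts $T$-nilpotence. So $\pi$ is onto.

Suppose $0\neq x\in D\cap U^{(Z\setminus Z_0)}$. Choose a summand $Q=U^n$ of $U^{(Z\setminus Z_0)}$ containing $x=(x_1,\dots,x_n)$, with $n$ minimal. Let $y=(u,0,\dots,0)\in Q$, and choose $\sigma$ fixing $x$ with $\sigma(y)\in D$. Then $\sigma(y)\in W$. Composing $\sigma$ with a projection onto $Q$ that kills $U^{(Z_0)}$, we get $\tau\in\End(Q)$ that fixes $x$ and kills $y$. So $\tau_{11}\in\m$ and $x_1=(1-\tau_{11})^{-1}\sum_{k>1}\tau_{1k}(x_k)$. Thus $x$ lies in the graph of a map $U^{n-1}\to U$. That graph is a summand isomorphic to $U^{n-1}$, contrary to minimality.
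\end{proof}

\subsection{Abstract elementary classes}
An \emph{AEC of modules} is an AEC $\K=(K,\lea)$ in the language of $R$-modules whose members, called \emph{models}, are modules \cite[4.1]{Bal}. From now on $\kappa=\LS(\K)$. If $M\lea N$ we say that $M$ is \emph{strong} in $N$. Besides invariance under isomorphism and the L\"owenheim--Skolem axiom, we use the following.
\begin{itemize}
\item \emph{Coherence.} If $M_0\subseteq M_1$ are both strong in $N$, then $M_0\lea M_1$.
\item \emph{Directed unions.} The union of a $\lea$-directed family is a model in which each member is strong. If each member is strong in $N$, so is the union.
\end{itemize}

An expansion $\N$ of a model $N$ is \emph{admissible} if all its substructures are strong in $N$. By Shelah's presentation theorem \cite[Chapter 4]{Bal}, every model has an admissible expansion by $\kappa$ function symbols. Any further expansion is admissible too. We use Morley's method in the following form, which is what its proof by the Erd\H{o}s--Rado theorem gives.

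\begin{fact}[{\cite{Mor}, see \cite[Appendix A]{Bal}}]\label{morley}
Let $\N$ be a structure whose vocabulary has size at most $\chi\geq\aleph_0$, and let $X$ be a well-ordered subset of $\N$ with $|X|\geq h(\chi)$. There is a functor $I\mapsto\N(I)$ from linear orders to structures, both with embeddings, such that:
\begin{enumerate}
\item $\N(I)$ is generated by distinct elements $a_i$, $i\in I$, and $f:I\to I'$ induces $a_i\mapsto a_{f(i)}$.
\item For all $n<\omega$ and $\nu<h(\chi)$ there is $Y\subseteq X$ with $|Y|>\nu$ such that, for all $b_0<\dots<b_{n-1}$ in $Y$, the map $a_k\mapsto b_k$ extends to an embedding $\N(n)\to\N$.
\end{enumerate}
\end{fact}

For finite $s\subseteq I$, an embedding $\N(s)\to\N$ as in (2) is a \emph{realization} of $s$. Unless stated otherwise, $X$ is all of $\N$. The structure $\N(I)$ is the directed union of the $\N(s)$, so it satisfies every universal sentence true in $\N$.

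If $\N$ is admissible, then coherence and directed unions show that the module $\N(I)$ is a model and that $\N(s)\lea\N(I)$. In particular, a model of cardinality at least $h(\kappa)$ yields arbitrarily large models. If $\N_0$ is an admissible reduct of $\N$, we write $\N_0(I)$ for the substructure generated by the $a_i$ in the smaller vocabulary. This is again a functor, and $\N_0(I)\lea\N(I)$.

\section{Main results}

We first find the modules $B$ and $U$. We then transfer categoricity upward, treat classes closed under direct sums, and finally transfer downward.

\subsection{Ehrenfeucht--Mostowski modules}
By a \emph{dense} order we mean a non-empty dense linear order without endpoints. The claim in the next proof is modelled on Moore's proof that simplicial groups are Kan complexes \cite[17.1]{May}.

\begin{lemma}\label{split}
Let $F$ be a functor from linear orders to modules, both with embeddings, such that $F(I)$ is always the union of the $F(s)$ for finite $s\subseteq I$. If $J\subseteq I$ is a dense order, then $F(J)$ is a summand of $F(I)$.
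\end{lemma}
\begin{proof}
For finite $s\subseteq I$ let $P(s)$ be the free abelian group on the order embeddings $s\to J$. For $t\subseteq s$, restriction gives a homomorphism $x\mapsto x\rest t$ from $P(s)$ to $P(t)$.

\emph{Claim.} Let $s=\{s_1<\dots<s_n\}$ with $n\geq1$. If $x_t\in P(t)$, for $t\subsetneq s$, are compatible with restriction, then some $x\in P(s)$ restricts to all of them.

Let $t_k=s\setminus\{s_k\}$. Starting from $x=0$, suppose that $x\rest t_i=x_{t_i}$ for all $i<k$. Put $y=x_{t_k}-x\rest t_k$. By compatibility, $y\rest(t_i\cap t_k)=0$ for $i<k$. Let $T\subseteq J$ be a finite set containing the ranges of the embeddings that occur in $y$. Choose $b^*\in J$ above $T$. For each $b\in T$ choose $b^-<b$ in $J$ with $[b^-,b)\cap T=\emptyset$.

Extend each embedding $\varphi:t_k\to T$ to an embedding $\varphi':s\to J$ by putting $\varphi'(s_k)=\varphi(s_{k+1})^-$ if $k<n$, and $\varphi'(s_n)=b^*$ if $k=n$. By linearity we get $y'\in P(s)$ with $y'\rest t_k=y$. For $i<k$, the map $\varphi'\rest t_i$ depends only on $\varphi\rest(t_i\cap t_k)$, so $y'\rest t_i=0$. Thus $x+y'$ has the required restrictions to $t_1,\dots,t_k$. The claim follows by induction on $k$.

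By recursion on $|s|$, choose $r_s\in P(s)$ compatibly with restriction: take the inclusion if $s\subseteq J$, and use the claim otherwise. If $r_s=\sum c_\varphi\varphi$, consider $\sum c_\varphi F(\varphi):F(s)\to F(J)$. These maps are compatible, and their union is a retraction of $F(I)$ onto $F(J)$.
\end{proof}

\begin{theorem}\label{decomp}
Let $F$ be as in Lemma \ref{split}, with $F(s)$ small for finite $s$. If $I$ is dense, then $F(I)$ is a direct sum of small modules. Consequently, if $\K$ has arbitrarily large models, then some model has a summand $V^{(\kappa^+)}$ with $V$ small and non-zero.
\end{theorem}
\begin{proof}
We argue by induction on $|I|$. If $I$ is countable, $F(I)$ is small. Otherwise $I$ is the union of a continuous chain of dense orders $I_\alpha$ of smaller cardinality. By Lemma \ref{split}, $F(I_{\alpha+1})=F(I_\alpha)\oplus C_\alpha$, so $F(I)=F(I_0)\oplus\bigoplus_\alpha C_\alpha$. Each term is a direct sum of small modules, by the induction hypothesis and Fact \ref{walker}.

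For the second assertion, apply Fact \ref{morley} with $\chi=\kappa$ to an admissible expansion of a large model, and take $I$ dense of cardinality $(2^\kappa)^+$. The model $\N(I)$ is a direct sum of $(2^\kappa)^+$ non-zero small modules. These have at most $2^\kappa$ isomorphism types, so one type occurs at least $\kappa^+$ times.
\end{proof}

\begin{lemma}\label{homog}
Assume $M=A\oplus V^{(Z)}$ is a model, $V$ is small and $|Z|>\kappa$.
\begin{enumerate}
\item There are a small $A_0\subseteq A$ and $X\subseteq Z$ with $|X|=\kappa$ such that $A_0\oplus V^{(X)}\lea M$.
\item For any such $A_0$ and every $Y\subseteq Z$ with $|Y|\geq\kappa$, we have $A_0\oplus V^{(Y)}\lea M$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), take the union of an $\omega$-chain that alternates between small strong submodules of $M$ and small submodules $A'\oplus V^{(X')}$ with $A'\subseteq A$ and $|X'|=\kappa$. For (2), if $|Y|=\kappa$, then a permutation of $Z$ maps $X$ onto $Y$ and induces an automorphism of $M$ fixing $A$. The general case follows by coherence and directed unions.
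\end{proof}

\subsection{The model in the categoricity cardinal}

\begin{hypothesis}\label{hyp}
$\K$ is an AEC of modules which is $\lambda$-categorical for some $\lambda>\kappa=\LS(\K)$. Some model has a summand $V^{(\kappa^+)}$ with $V$ small and non-zero.
\end{hypothesis}

By Theorem \ref{decomp}, this holds under the assumptions of the Main Theorem. We assume it in this subsection and in Subsections \ref{ssup} and \ref{ssdown}.

\begin{lemma}\label{strong}
There is a small module $B\cong B\oplus V^{(\kappa)}$ such that $B\oplus P\lea B\oplus P'$ whenever $P$ is a summand of $P'\in\Add(V)$.
\end{lemma}
\begin{proof}
Let $B=A_0\oplus V^{(X)}$ be given by Lemma \ref{homog}(1). By Lemma \ref{homog}(2) and coherence, $B\lea B\oplus V^{(\kappa)}$. Suppose $P'$ is small. Each of the inclusions of $B\oplus P$ and $B\oplus P'$ in $B\oplus P'\oplus V^{(\kappa)}$ is isomorphic to $B\subseteq B\oplus V^{(\kappa)}$. So both are strong, and coherence applies. In general, $P$ and its complement are direct sums of small modules by Fact \ref{walker}, and we take directed unions of finite subsums.
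\end{proof}

Fix $B$. The model of cardinality $\lambda$ is $M_\lambda=B\oplus V^{(\lambda)}$. Let $\A$ be the class of small modules in $\Add(V)$. Categoricity and Lemma \ref{support} give:
\begin{equation}\label{eq3}
\text{if }\|X\|\leq\lambda\text{ and }M_\lambda\oplus X^{(\lambda)}\text{ is a model, then }X\in\Add(V).
\end{equation}
If $0\neq W\in\A$, then $B\oplus W^{(\lambda)}\cong M_\lambda$, so $V\in\Add(W)$ by Lemma \ref{support}. As in \cite{ST,Zha}, the swindle gives
\begin{equation}\label{eq4}
W^{(\kappa)}\cong W^{(\kappa)}\oplus V^{(\kappa)}\cong V^{(\kappa)}\qquad(0\neq W\in\A).
\end{equation}

The next proof uses a long chain of non-split extensions, an idea that appears in \cite{Trl}.

\begin{lemma}\label{local}
If $Y\in\A$, then the union of any directed family of summands of $Y$ is a summand of $Y$.
\end{lemma}
\begin{proof}
For $X\subseteq Y$ in $\A$, write $X\preceq Y$ if $M_\lambda\oplus X^{(\lambda)}\lea M_\lambda\oplus Y^{(\lambda)}$. This relation is transitive and has the following properties.
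\begin{enumerate}
\item[(a)] If $X$ is a summand of $Y$, then $X\preceq Y$. This is Lemma \ref{strong}.
\item[(b)] For $Z\in\A$, we have $X\preceq Y$ if and only if $Z\oplus X\preceq Z\oplus Y$. Indeed, $M_\lambda\oplus Z^{(\lambda)}\cong M_\lambda$.
\item[(c)] If $X$ is the union of a $\preceq$-directed family and $\|X\|\leq\lambda$, then $X\in\Add(V)$ by \eqref{eq3}. If $X$ is small, each member is $\preceq X$, and $X\preceq Y$ whenever each member is $\preceq Y$.
\end{enumerate}
Call $X\in\A$ \emph{closed} if $X\preceq Y$ implies that $X$ is a summand of $Y$. By (a) and (c), it suffices to show that every $X\in\A$ is closed. By (b) and $V^{(\kappa)}\oplus X\cong V^{(\kappa)}$, it suffices to show that $V^{(\kappa)}$ is closed.

We build a continuous $\preceq$-chain $(L_\alpha)_{\alpha<\kappa^+}$ in $\A$ with $L_0=V$. If $L_\alpha$ is closed, let $L'_\alpha=L_\alpha$. Otherwise choose $L'_\alpha\succeq L_\alpha$ in which $L_\alpha$ is not a summand. Let $L_{\alpha+1}$ be the external direct sum $L'_\alpha\oplus\bigoplus_{\beta\leq\alpha}L_\beta$. At limits use (c).

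The union $L$ is in $\Add(V)$ by (c), so it is a direct sum of small modules. Hence $L_\delta$ is a summand of $L$ for all $\delta$ in a closed unbounded subset of $\kappa^+$. By construction, each such $L_\delta$ is closed. Let $(\delta_\xi)_{\xi\leq\kappa}$ be the first elements of this set. Put $W=L_{\delta_0}$ and write $L_{\delta_{\xi+1}}=L_{\delta_\xi}\oplus Z_\xi$.

The module $L_{\delta_\xi+1}$ has a summand of the form $L_{\delta_\xi}\oplus W_\xi$ with $W_\xi\cong W$. We may choose the complement $W_\xi$ inside $Z_\xi$. Then $L_{\delta_\xi}\oplus W_\xi\preceq L_{\delta_\xi}\oplus Z_\xi$, so $W_\xi\preceq Z_\xi$ by (b). As $W$ is closed, $W_\xi$ is a summand of $Z_\xi$. Therefore $L_{\delta_\kappa}=L_{\delta_0}\oplus\bigoplus_{\xi<\kappa}Z_\xi$ has a summand $W^{(\kappa)}$. By \eqref{eq4}, the closed module $L_{\delta_\kappa}$ is isomorphic to $V^{(\kappa)}$.
\end{proof}

If the conclusion of Lemma \ref{local} held for all $Y\in\Add(V)$, we could now quote \cite{AS}. We have it only for small $Y$, so we argue directly. The proof combines an iteration from the theory of envelopes \cite{Eno} with an argument of Bass \cite{Bas}.

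\begin{theorem}\label{findU}
There is a $T$-local module $U\in\A$. Hence $\Add(U)=\Add(V)$, $B\cong B\oplus U^{(\kappa)}$ and $M_\lambda\cong B\oplus U^{(\lambda)}$.
\end{theorem}
\begin{proof}
Let $(X_i)$ be a direct system of at most $\kappa$ modules from $\A$. The kernel of $\bigoplus X_i\to\varinjlim X_i$ is the directed union of the kernels of the split epimorphisms $\bigoplus_{i\in s}X_i\to X_{\max s}$, where $s$ is finite and has a greatest element. By Lemma \ref{local} this kernel is a summand. In particular $\varinjlim X_i\in\A$.

Given $X\in\A$ and $0\neq x\in X$, enumerate $X=\{y_\alpha:\alpha<\kappa\}$. Build a direct system $(X_\alpha)_{\alpha\leq\kappa}$ in $\A$ with $X_0=X$, taking direct limits at limit stages. For $X_\alpha\to X_{\alpha+1}$ take a map into a module of $\A$ that kills the image of $y_\alpha$ but not that of $x$, if there is one, and the identity otherwise. The image of $x$ in $X_\kappa$ is non-zero.

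Start from $V$, repeat this construction $\omega$ times, and let $U\in\A$ be the direct limit. Let $u\neq0$ be the image of $x$. Suppose an endomorphism of $U$ kills $y$ but not $u$. Then a preimage of $y$ was killed at its stage of the construction, so $y=0$. Thus
\[\m:=\{f\in\End(U):f(u)=0\}\]
is exactly the set of non-injective endomorphisms. In particular, an endomorphism that fixes a non-zero element fixes $u$. Also $U$ is indecomposable, because for an idempotent $e$ one of $e$ and $1-e$ is injective.

Let $f_1,f_2,\ldots\in\End(U)$, $x\in U$ and $x_k=f_k\cdots f_1(x)$. We claim that
\begin{equation}\label{eq5}
gf_{k+1}(x_k)=x_k\quad\text{for some }k\text{ and some }g\in\End(U).
\end{equation}
Define $\varphi\in\End(U^{(\omega)})$ by $\varphi\iota_n=\iota_n-\iota_{n+1}f_{n+1}$. It is injective, and its image is the kernel of the map onto the direct limit of the $f_n$. By the first paragraph it has a left inverse $\rho$. The entries of $\rho$ satisfy $\rho_{kn}-\rho_{k,n+1}f_{n+1}=\delta_{kn}$, whence $\rho_{k0}=(1+\rho_{k,k+1}f_{k+1})f_k\cdots f_1$. Since $\rho_{k0}(x)=0$ for large $k$, we get \eqref{eq5}.

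If all $f_k$ are in $\m$, then $gf_{k+1}$ kills $u$, so \eqref{eq5} forces $x_k=0$. This is $T$-nilpotence of $\m$. Now let $f\notin\m$, and apply \eqref{eq5} with all $f_k=f$ and $x=u$. Then $gf$ fixes $f^k(u)\neq0$, so $1-gf\in\m$. Hence $1-gf$ is locally nilpotent and $gf$ is invertible. As $U$ is indecomposable, $f$ is invertible. So the non-units of $\End(U)$ form the additive group $\m$, and $U$ is $T$-local. The remaining assertions follow from \eqref{eq4}.
\end{proof}

\subsection{Upward transfer}\label{ssup}
From now on $U$ is given by Theorem \ref{findU}, and $\sqsubseteq$ refers to this $U$.

\begin{lemma}\label{samesize}
If $M\lea M'$ both have cardinality $\lambda$, then $M\sqsubseteq M'$.
\end{lemma}
\begin{proof}
By categoricity there is a continuous $\lea$-chain $(N_\alpha)_{\alpha\leq\kappa^+}$ of models of cardinality $\lambda$ in which every inclusion $N_\alpha\subseteq N_{\alpha+1}$ is isomorphic to $M\subseteq M'$. Write $N_{\kappa^+}=B\oplus P$ with $P\cong U^{(\lambda)}$. Choose $\alpha<\kappa^+$ with $B\subseteq N_\alpha$. For $\beta\geq\alpha$ we have $N_\beta=B\oplus P_\beta$, where $P_\beta=P\cap N_\beta$. By \eqref{eq1}, it suffices to show that $P_\beta\in\Add(U)$.

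Since $N_\beta\cong M_\lambda$, we can write $N_\beta=G\oplus U^{(\lambda)}$ with $G$ small and containing the above copy of $B$. So $P_\beta=Q\oplus P'$ with $Q$ small and $P'\cong U^{(\lambda)}$. By Lemma \ref{mono}, $P'$ is a summand of $P$. Thus $B\oplus P'\lea N_{\kappa^+}$ by Lemma \ref{strong}, and coherence gives $B\oplus P'\lea(B\oplus P')\oplus Q$.

By categoricity, $N\lea N\oplus Q$ for every model $N$ of cardinality $\lambda$. By induction, the modules $M_\lambda\oplus Q^{(\gamma)}$ for ordinals $\gamma\leq\lambda$ form a continuous $\lea$-chain. Hence $Q\in\Add(U)$ by \eqref{eq3}.
\end{proof}

\begin{lemma}\label{climb}
Let $C\lea N$ with $\|C\|\geq\kappa$. Assume $C\sqsubseteq C'$ whenever $C\lea C'\lea N$ and $\|C'\|=\|C\|$. Then $C\sqsubseteq N$.
\end{lemma}
\begin{proof}
We show by induction on $\|N'\|$ that $C\sqsubseteq N'$ whenever $C\lea N'\lea N$. If $\|N'\|>\|C\|$, then $N'$ is the union of a continuous $\lea$-chain of smaller models $N_\alpha$ with $N_0=C$. By induction $C\sqsubseteq N_\alpha$ for all $\alpha$. So $N_\alpha\sqsubseteq N_{\alpha+1}$ by \eqref{eq1}, and $C\sqsubseteq N'$.
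\end{proof}

\begin{theorem}\label{up}
For every $\mu\geq\lambda$, the unique model of cardinality $\mu$ is $B\oplus U^{(\mu)}$. If $N\lea N'$ and $\|N\|\geq\lambda$, then $N\sqsubseteq N'$.
\end{theorem}
\begin{proof}
The module $B\oplus U^{(\mu)}$ is a model by Lemma \ref{strong}. Given $N\lea N'$ with $\|N\|\geq\lambda$, choose $C\lea N$ of cardinality $\lambda$. Lemmas \ref{samesize} and \ref{climb} give $C\sqsubseteq N$ and $C\sqsubseteq N'$. Hence $N\cong B\oplus U^{(\|N\|)}$, and $N\sqsubseteq N'$ by \eqref{eq1}.
\end{proof}

\begin{remark}
Every pair $B,U$ occurs. If $U$ is $T$-local and $U$ and $B\cong B\oplus U^{(\kappa)}$ are small, then the modules $B\oplus U^{(\theta)}$ ordered by $\sqsubseteq$ form an AEC with L\"owenheim--Skolem number at most $\kappa$. Coherence is \eqref{eq2}, and the chain axioms follow from \eqref{eq1}.
\end{remark}

\subsection{Classes closed under direct sums}
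We say that $\K$ is \emph{closed under direct powers} if it has a non-zero model and $M^{(\theta)}$ is a model for every model $M$ and every $\theta>0$. Such a class obviously has a model $V^{(\kappa^+)}$ with $V$ small and non-zero. So this subsection does not depend on Fact \ref{morley}.

\begin{theorem}\label{powers}
Assume $\K$ is an AEC of modules closed under direct powers. The following are equivalent.
\begin{enumerate}
\item $\K$ is $\lambda$-categorical in \emph{all} $\lambda>\LS(\K)$.
\item $\K$ is $\lambda$-categorical in \emph{some} $\lambda>\LS(\K)$.
\item There is a $T$-local module $U$ such that every model is a direct sum of copies of $U$.
\item There is a module $U$ of cardinality at most $\LS(\K)$ such that every model is a direct sum of copies of $U$.
\end{enumerate}
\end{theorem}
\begin{proof}
$(1)\Rightarrow(2)$: Clear.

$(2)\Rightarrow(3)$: Hypothesis \ref{hyp} holds. If $N$ is a non-zero model and $\nu=\lambda+\|N\|$, then $N^{(\nu)}\cong B\oplus U^{(\nu)}$ by Theorem \ref{up}. So $N\in\Add(U)$ by Lemma \ref{support}, and Lemma \ref{mono} applies.

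$(3)\Rightarrow(4)$: There is a non-zero small model, so $U$ is small.

$(4)\Rightarrow(1)$: Powers of a non-zero small model give a model of each cardinality $\lambda>\kappa$, and any such model is $U^{(\lambda)}$.
\end{proof}

\begin{cor}\label{rings}
Assume $\K$ is an AEC of modules closed under direct powers, and let $\lambda>\LS(\K)$.
\begin{enumerate}
\item Suppose $R$ is a model. Then $\K$ is $\lambda$-categorical if and only if all models are projective and $R\cong M_n(k)$ for a local ring $k$ with left $T$-nilpotent maximal ideal.
\item Suppose all injective modules are models. Then $\K$ is $\lambda$-categorical if and only if all models are injective and $R\cong M_n(k)$ for a local left artinian ring $k$.
\item Suppose all pure-injective modules are models. Then $\K$ is $\lambda$-categorical if and only if $R\cong M_n(D)$ for a division ring $D$.
\end{enumerate}
\end{cor}
\begin{proof}
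We use condition (3) of Theorem \ref{powers}.

(1) If $R\cong U^n$, then $U\cong Re$ for an idempotent $e$, and $R\cong M_n(k)$ with $k=eRe$. The endomorphisms of $Re$ are the right multiplications by elements of $k$. So $Re$ is $T$-local exactly when $k$ is local with left $T$-nilpotent maximal ideal. Conversely, for such a matrix ring the projective modules are the direct sums of copies of $Re$, by Lemma \ref{mono}.

(2) If $\K$ is $\lambda$-categorical, the injective hull of each simple module is isomorphic to $U$. So there is a unique simple module $S$, and every injective module is a direct sum of copies of its hull $U$. Then $R$ is left noetherian \cite[3.48]{Lam2} and every non-zero module has non-zero socle. Hence $R$ is left artinian, and all models are injective. As $S$ is unique, $R\cong M_n(k)$ with $k$ local \cite[23.10]{Lam1}, and $k$ is left artinian. Conversely, over such a ring every injective module is a direct sum of copies of the hull of $S$. This hull is small because it embeds in a small model, so Theorem \ref{powers}(4) holds.

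(3) If $\K$ is $\lambda$-categorical, then (2) applies. The module $S$ has finite length over its endomorphism ring, so it is pure-injective. Hence $S$ is a model and is injective. Thus $U=S$ and $R$ is simple artinian. The converse is clear.
\end{proof}

\begin{remark}\label{four}
With pure embeddings, the flat, absolutely pure, locally injective and locally pure-injective modules form AECs closed under direct sums \cite{MA,MA2}. Flat modules over left perfect rings are projective. Over left noetherian rings, the absolutely pure and the locally injective modules are exactly the injective ones. So Corollary \ref{rings} contains the main theorem of \cite{MA}. It also shows, for an arbitrary ring $R$, that the absolutely pure (or locally injective) modules are categorical in all $\lambda>\ccr$ if and only if $R\cong M_n(k)$ with $k$ local and left artinian.
\end{remark}

Neither closure under direct powers nor the AEC axioms can be dropped from our results.

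\begin{example}\
\begin{enumerate}
\item Take the $\mathbb{Q}$-vector spaces together with the groups isomorphic to pure subgroups of the $p$-adic integers, ordered by pure embeddings. The latter are the torsion-free $\mathbb{Z}_{(p)}$-modules $G$ with $\bigcap_n p^nG=0$ and $|G/pG|\leq p$. So this is an AEC with $\LS(\K)=\aleph_0$. It is $\mu$-categorical exactly when $\mu>2^{\aleph_0}$.
\item Let $R$ be the trivial extension of $\mathbb{F}_2$ by a vector space of dimension $\aleph_0$. Every module has essential socle, so the non-zero injective modules are the $\Hom_{\mathbb{F}_2}(R,\mathbb{F}_2^{(\theta)})$ with $\theta\geq1$. This module has cardinality $\max(2,\theta)^{\aleph_0}$. Hence the injective modules are categorical in $(2^\nu)^+$ for every infinite $\nu$, but none has cardinality of cofinality $\omega$. This answers \cite[Question 4.2]{MA} negatively for injective modules.
\end{enumerate}
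\end{example}

\subsection{Downward transfer}\label{ssdown}
We return to Hypothesis \ref{hyp} and call a model \emph{large} if it has cardinality at least $\lambda$. The first three lemmas reduce downward transfer to finding many copies of $U$ in a given model.

\begin{lemma}\label{good}
Let $C\lea M$ with $C$ small and $M$ large. If $C$ contains a summand $Q\cong U^{(\kappa)}$ of $M$, then $C\sqsubseteq M$.
\end{lemma}
\begin{proof}
Write $M=G\oplus P$ with $G\supseteq C$ small and $P\cong U^{(\|M\|)}$. Then $G=G_0\oplus Q$ for some $G_0$, and $C=(C\cap G_0)\oplus Q$. Apply Lemma \ref{homog}(2) to the decomposition $M=G_0\oplus(Q\oplus P)$, with $U$ in place of $V$. It gives $C\oplus P\lea M$. By Theorem \ref{up}, $C\sqsubseteq C\oplus P\sqsubseteq M$.
\end{proof}

\begin{lemma}\label{many}
If a model $N$ has a submodule isomorphic to $U^{(h(\kappa))}$, then $N\cong B\oplus U^{(\|N\|)}$.
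\end{lemma}
\begin{proof}
Write the submodule as $\bigoplus_{a\in X}Q_a$, where $Q_a\cong U^{(\kappa)}$ and the index set $X$ is a subset of $N$ of size $h(\kappa)$. Call $a$ \emph{safe} if every small $C\lea N$ containing $Q_a$ has a strong embedding into a large model that maps $Q_a$ onto a summand.

Suppose no $a\in X$ is safe, and choose witnesses $C_a$. Take an admissible expansion $\N$ of $N$ with $\kappa$ symbols. Include unary functions whose values at $a$ enumerate $C_a$, and unary functions $g_q$ such that $q\mapsto g_q(a)$ is an isomorphism $U^{(\kappa)}\to Q_a$. Apply Fact \ref{morley} to $X$, and let $M=\N(\lambda)=B\oplus P$ with $P\cong U^{(\lambda)}$.

The maps $q\mapsto g_q(a_i)$ embed $U^{(\kappa)}$ in $M$, and their images $Q_i$ are independent. Since $B$ is small, $Q_i\cap B=0$ for some $i$. The projection $Q_i\to P$ is then injective, so it splits by Lemma \ref{mono}. Hence $Q_i$ is a summand of $M$. Take a realization of $\{i\}$, sending $a_i$ to $a\in X$. Its image contains $C_a$, and its inverse embeds $C_a$ strongly in $M$ and maps $Q_a$ onto $Q_i$. This contradicts the choice of $C_a$.

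So some $a$ is safe. Fix a small $C\lea N$ containing $Q_a$. Let $C'$ be small with $C\lea C'\lea N$, and embed $C'$ in a large model $M$ as in the definition. By Lemma \ref{good}, $C\sqsubseteq M$ and $C'\sqsubseteq M$. So $C\sqsubseteq C'$ by \eqref{eq2}, and Lemma \ref{climb} gives $C\sqsubseteq N$. Therefore, for large $\nu$,
\[N\oplus U^{(\nu)}\cong C\oplus U^{(\nu)}\cong M\oplus U^{(\nu)}\cong B\oplus U^{(\nu)}.\]
Now apply Lemma \ref{cancel}.
\end{proof}

\begin{lemma}\label{diff}
Let $N$ be a model and let $C'\subseteq C$ be small modules such that $U$ embeds in $C/C'$. Assume that for every $\nu<h(\kappa)$ there are more than $\nu$ homomorphisms $C\to N$, any two of which have a difference with kernel $C'$. Then $N\cong B\oplus U^{(\|N\|)}$.
\end{lemma}
\begin{proof}
Let $N_0\subseteq N$ be a submodule with $\|N_0\|<h(\kappa)$. Take such a family for $\nu=\|N_0\|+\kappa$ and fix a member $e$. For $c\in C\setminus C'$, distinct members $e'$ have distinct values at $c$. So at most $\nu$ of them have $(e'-e)(c)\in N_0$ for some $c\in C\setminus C'$. For any other $e'$, the image of $e'-e$ is isomorphic to $C/C'$ and meets $N_0$ trivially. By recursion we find $h(\kappa)$ independent copies of $U$ in $N$, and Lemma \ref{many} applies.
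\end{proof}

\begin{theorem}\label{countable}
Assume $U$ is countably generated. Then every model $N$ with $\|N\|\geq h(\kappa)$ is isomorphic to $B\oplus U^{(\|N\|)}$.
\end{theorem}
\begin{proof}
Let $y_0=u,y_1,\dots$ generate $U$. For a module $X$, consider the tree of tuples $(x_0,\dots,x_n)$ from $X$ such that $y_k\mapsto x_k$ defines a homomorphism on $\sum_{k\leq n}Ry_k$. Let $\rk_X$ be its foundation rank. A tuple has rank $\infty$ exactly when it comes from a homomorphism $U\to X$. The rank of a tuple does not change on passing to a summand that contains it.

As $B$ is small, some $\gamma<\kappa^+$ is not the rank of any tuple in $B$. Every finite tuple in a large model lies in a summand isomorphic to $B$. So $\gamma$ is not a rank in any large model.

Take an admissible expansion $\N$ of $N$ with $\kappa$ symbols that includes:
\begin{itemize}
\item predicates for $\rk_N(\bar x)\geq\beta$, for $\beta\leq\gamma+1$;
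\item for each $\beta\leq\gamma$, functions choosing $x$ with $\rk_N(\bar x,x)\geq\beta$ whenever $\rk_N(\bar x)>\beta$;
\item constants for a tuple of rank $\gamma$, if $N$ has one;
\item unary functions $g_y$, $y\in U$, such that $y\mapsto g_y(x)$ is a homomorphism sending $u$ to $x$ whenever $\rk_N(x)=\infty$.
\end{itemize}
Let $\theta=\lambda+(2^\kappa)^+$ and $M=\N(\theta)=B\oplus P$ with $P\cong U^{(\theta)}$. By induction on $\beta\leq\gamma+1$, the predicate for $\beta$ defines $\rk_M(\bar x)\geq\beta$ in $M$. One direction uses the chosen functions. For the other, realize in $\N$ a finite set supporting $\bar x$ and a witness.

It follows that $N$ has no tuple of rank $\gamma$. So every tuple of rank at least $\gamma$ in $N$ has rank $\infty$. Each $x\in S(P)$ has rank $\infty$ in $M$, so it satisfies the predicate for $\gamma$. Hence $y\mapsto g_y(x)$ is a homomorphism $U\to M$ sending $u$ to $x$.

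Since $|S(P)|>\kappa$, some $n$-ary term $t$ takes two different values in $S(P)$ on increasing tuples of generators. For increasing $n$-tuples $s,s'$ from $\theta$, write $s<s'$ if $s$ lies entirely below $s'$. By indiscernibility, $e_s(y)=g_y(t(a_s))$ is a homomorphism with $e_s(u)=t(a_s)$ for every $s$. Moreover $t(a_s)\neq t(a_{s'})$ whenever $s<s'$, since otherwise $t$ would be constant.

There are at most $2^\kappa$ maps $U\to B$. So for some $s<s'$ the maps $e_s$ and $e_{s'}$ have the same projection to $B$. Then $e_s-e_{s'}$ maps $U$ into $P$ and does not kill $u$, so it is injective. Apply Fact \ref{morley}(2) to $2n$-tuples and cut $Y$ into consecutive blocks of length $n$. This gives the hypothesis of Lemma \ref{diff} with $C=U$ and $C'=0$.
\end{proof}

For arbitrary $U$, ranks need not detect homomorphisms out of $U$. We work with homomorphisms into $B$ instead, at the price of a vocabulary of size $2^\kappa$.

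\begin{theorem}\label{general}
Every model $N$ with $\|N\|\geq h(2^\kappa)$ is isomorphic to $B\oplus U^{(\|N\|)}$.
\end{theorem}
\begin{proof}
\emph{Step 1: the expansions.} For a small submodule $C\subseteq N$, let $\F(C)$ be the set of homomorphisms $C\to B$ that extend to every submodule of $N$ which contains $C$ and has cardinality at most $2^\kappa$. Since $|\Hom(C,B)|\leq2^\kappa$, there is one such submodule $\widehat C$ to which no other homomorphism extends. Thus
\begin{equation}\label{eq6}
\F(C)=\Hom(C^*,B)\rest C\quad\text{whenever }\widehat C\subseteq C^*\subseteq N\text{ and }\|C^*\|\leq2^\kappa.
\end{equation}
It follows that $\F(C_1)\rest C=\F(C)$ for small $C\subseteq C_1$. For an $n$-tuple $\bar b$ from $B$, define a subgroup of $N^n$ by
\[H_{\bar b}=\{\bar x: f(\bar x)\in\End(B)\bar b\text{ for all }f\in\F(C)\}.\]
Here $C$ is any small submodule containing $\bar x$, and its choice does not matter.

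Let $\N_0$ be an admissible expansion of $N$ with $\kappa$ symbols that includes:
\begin{itemize}
\item the predicates $H_{\bar b}$;
\item tuples of functions $r_{\bar b}$ sending each tuple to a fixed representative of its coset modulo $H_{\bar b}$;
\item for $b'\in B$, a function that sends $\bar x$ to some $z$ with $(\bar x,z)\in H_{\bar bb'}$, whenever there is one.
\end{itemize}
Expand $\N_0$ to $\N$ by $2^\kappa$ functions so that, if $\bar x$ generates $C$ in $\N_0$, the substructure it generates in $\N$ contains $\widehat C$. Apply Fact \ref{morley} with $\chi=2^\kappa$. Let $I$ be dense of cardinality $\lambda+(2^\kappa)^+$, and let $M=\N_0(I)$. By Theorem \ref{up}, $M$ is a summand of $\N(I)$.

\emph{Step 2: in $M$ the predicate $H_{\bar b}$ defines $\Hom(B,M)\bar b$.} For finite $s\subseteq I$ let $\F_s=\Hom(\N(s),B)\rest\N_0(s)$. By \eqref{eq6}, every realization of $s$ identifies $\F_s$ with $\F(C)$, where $C$ is the image of $\N_0(s)$. Hence $\F_{s'}\rest\N_0(s)=\F_s$ for $s\subseteq s'$.

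So each $f\in\F_s$ extends to $\N_0(J)$ for a countable dense $J$ with $s\subseteq J\subseteq I$. By Lemma \ref{split} it then extends to $M$. Conversely, each homomorphism $M\to B$ extends to $\N(I)$, so it restricts to a member of $\F_s$.

Therefore a tuple $\bar x$ from $M$ satisfies $H_{\bar b}$ if and only if $f(\bar x)\in\End(B)\bar b$ for all $f:M\to B$. Since $\bar x$ lies in a summand of $M$ isomorphic to $B$, this is equivalent to $\bar x\in\Hom(B,M)\bar b$.

\emph{Step 3: a copy of $U$.} Write $M=B\oplus P$ with $P\in\Add(U)$. Let $C=\N_0(1)$, and for $i\in I$ let $e_i:C\to M$ be the embedding onto $\N_0(\{i\})$. As $|I|>2^\kappa$, there are $i<j$ such that $e_i$ and $e_j$ have the same projection to $B$. Put $\delta=e_i-e_j$ and $D=\delta(C)\subseteq P$. Then $D\neq0$ because $a_i\neq a_j$. We check the hypothesis of Lemma \ref{forth}.

Let $\bar x=\delta(\bar c)$ and $y\in P$. Choose a split embedding $B\to M$ mapping some tuple $(\bar b,b')$ to $(\bar x,y)$. By Step 2, in $M$ we have
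\[H_{\bar b}=\End(M)\bar x\qquad\text{and}\qquad H_{\bar bb'}=\End(M)(\bar x,y).\]
The tuples $e_i(\bar c)$ and $e_j(\bar c)$ are congruent modulo $H_{\bar b}$, so they have the same representative. That is, $\delta(r_{\bar b}(\bar c))=0$. Replacing $\bar c$ by $\bar c-r_{\bar b}(\bar c)$, we may assume that $\bar c$ satisfies $H_{\bar b}$.

In $M$, every tuple in $H_{\bar b}$ extends to a tuple in $H_{\bar bb'}$. So the chosen function gives $z\in C$ such that $(\bar c,z)$ satisfies $H_{\bar bb'}$. Applying $e_i$ and $e_j$ and subtracting, we get $(\bar x,\delta(z))\in H_{\bar bb'}$. Hence some endomorphism of $M$ fixes $\bar x$ and sends $y$ to $\delta(z)\in D$. Composing with the projection onto $P$ gives the required endomorphism of $P$.

By Lemma \ref{forth}, $D$ is a non-zero member of $\Add(U)$. So $U$ embeds in $C/\ker\delta$. Fact \ref{morley}(2) for pairs now gives the hypothesis of Lemma \ref{diff} with $C'=\ker\delta$.
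\end{proof}

This completes the proof of the Main Theorem.

\begin{cor}
Shelah's Categoricity Conjecture holds for every AEC of modules with countable L\"owenheim--Skolem number, and for every AEC of modules closed under direct powers. For an arbitrary AEC of modules, it holds with $h(2^{\LS(\K)})$ in place of $h(\LS(\K))$.
\end{cor}

\subsection{Sentences of $L_{\omega_1,\omega}$}
For these classes we also reach the smaller threshold of the original conjecture. We use Scott sentences and the fact that the Hanf number of $L_{\omega_1,\omega}$ is $\beth_{\omega_1}$; see \cite{Kei}.

\begin{theorem}\label{infinitary}
Assume $R$ is countable and $\psi$ is an $L_{\omega_1,\omega}$-sentence in the language of $R$-modules whose models are modules. If $\psi$ is $\lambda$-categorical in \emph{some} $\lambda\geq\beth_{\omega_1}$, then it is $\mu$-categorical in \emph{all} $\mu\geq\beth_{\omega_1}$.
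\end{theorem}
\begin{proof}
The models of $\psi$, ordered by elementarity for a countable fragment containing $\psi$, form an AEC with $\kappa=\aleph_0$ and arbitrarily large models. Let $B$ and $U$ be given by Theorem \ref{up}. As $B\cong B\oplus U^{(\omega)}$, a back-and-forth argument gives $B\equiv_{\infty,\omega}B\oplus U^{(\nu)}$ for every $\nu$.

Let $\varphi$ be a Scott sentence of $B$. Then $\psi\wedge\neg\varphi$ has no model of cardinality at least $\lambda$, hence none of cardinality at least $\beth_{\omega_1}$. So any model $N$ of $\psi$ with $\|N\|\geq\beth_{\omega_1}$ has $N\equiv_{\infty,\omega}B$. For $\nu=\lambda+\|N\|$ we get $N\oplus U^{(\nu)}\equiv_{\infty,\omega}B\oplus U^{(\nu)}$. Thus $N\oplus U^{(\nu)}$ satisfies $\psi$, and it is isomorphic to $B\oplus U^{(\nu)}$ by Theorem \ref{up}. Lemma \ref{cancel} gives $N\cong B\oplus U^{(\|N\|)}$. Models exist in every infinite cardinality by Lemma \ref{strong}.
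\end{proof}

\section{Future work}

One case of Shelah's Categoricity Conjecture for modules is not settled here.

\begin{question}
Can $h(2^\kappa)$ be replaced by $h(\kappa)$ in Theorem \ref{general}?
\end{question}

By Theorem \ref{countable} and Lemma \ref{many}, a counterexample needs a module $U$ that is not countably generated, together with a model of cardinality at least $h(\kappa)$ that does not contain $U^{(h(\kappa))}$.

Arbitrarily large models were used only to obtain the summand in Hypothesis \ref{hyp}. This suggests a second question.

\begin{question}
If an AEC of modules is categorical in some $\lambda>\LS(\K)$, must it have arbitrarily large models?
\end{question}

\begin{thebibliography}{HMW}

\bibitem[AF]{AF} F. W. Anderson and K. R. Fuller, \emph{Rings and Categories of Modules}, 2nd ed., Springer, 1992.

\bibitem[AS]{AS} L. Angeleri H\"ugel and M. Saor\'{\i}n, \emph{Modules with perfect decompositions}, Math. Scand. 98 (2006), 19--43.

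\bibitem[Bal]{Bal} J. T. Baldwin, \emph{Categoricity}, University Lecture Series 50, Amer. Math. Soc., 2009.

\bibitem[Bas]{Bas} H. Bass, \emph{Finitistic dimension and a homological generalization of semi-primary rings}, Trans. Amer. Math. Soc. 95 (1960), 466--488.

\bibitem[Eno]{Eno} E. Enochs, \emph{Injective and flat covers, envelopes and resolvents}, Israel J. Math. 39 (1981), 189--209.

\bibitem[GV]{GV} R. Grossberg and M. VanDieren, \emph{Categoricity from one successor cardinal in tame abstract elementary classes}, J. Math. Log. 6 (2006), 181--201.

\bibitem[Har]{Har} M. Harada, \emph{On the exchange property in a directsum of indecomposable modules}, Osaka J. Math. 12 (1975), 719--736.

\bibitem[HS]{HS} B. Hart and S. Shelah, \emph{Categoricity over $P$ for first order $T$ or categoricity for $\phi\in L_{\omega_1\omega}$ can stop at $\aleph_k$ while holding for $\aleph_0,\dots,\aleph_{k-1}$}, Israel J. Math. 70 (1990), 219--235.

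\bibitem[HMW]{HMW} D. Herden, M. Mazari-Armida and M. D. Walton, \emph{Examples of non-tame abstract elementary classes of abelian groups}, arXiv:2605.07893.

\bibitem[Kei]{Kei} H. J. Keisler, \emph{Model Theory for Infinitary Logic}, North-Holland, 1971.

\bibitem[La1]{Lam1} T. Y. Lam, \emph{A First Course in Noncommutative Rings}, Springer, 1991.

\bibitem[La2]{Lam2} T. Y. Lam, \emph{Lectures on Modules and Rings}, Springer, 1999.

\bibitem[May]{May} J. P. May, \emph{Simplicial Objects in Algebraic Topology}, Van Nostrand, 1967.

\bibitem[MA1]{MA} M. Mazari-Armida, \emph{Characterizing categoricity in several classes of modules}, arXiv:2202.07900.

\bibitem[MA2]{MA2} M. Mazari-Armida, \emph{Some stable non-elementary classes of modules}, J. Symb. Log. 88 (2023), arXiv:2010.02918.

\bibitem[Mor]{Mor} M. Morley, \emph{Omitting classes of elements}, in: The Theory of Models, North-Holland, 1965, 265--273.

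\bibitem[OA1]{OA1} OpenAI, \emph{Eventual categoricity for abstract elementary classes}, preprint, September 2026, github.com/openai/math.

\bibitem[OA2]{OA2} OpenAI, \emph{A CH obstruction to a prescribed categoricity threshold}, preprint, September 2026, github.com/openai/math.

\bibitem[PS]{PS} G. Paolini and S. Shelah, \emph{On the problem of stability of abstract elementary classes of modules}, arXiv:2512.02545.

\bibitem[\v{S}T]{ST} J. \v{S}aroch and J. Trlifaj, \emph{Deconstructible abstract elementary classes of modules and categoricity}, arXiv:2312.02623.

\bibitem[Trl]{Trl} J. Trlifaj, \emph{Categoricity for transfinite extensions of modules}, arXiv:2212.04433.

\bibitem[Zha]{Zha} X. Zhang, \emph{Characterizing categoricity in the class $\operatorname{Add}(M)$}, arXiv:2502.19641.

\end{thebibliography}

\end{document}
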